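\documentclass[12pt,leqno]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand\R{\mathbb R}
\newcommand\eps{\varepsilon}
\newcommand\de{\delta}
\newcommand\la{\lambda}
\newcommand\pa{\partial}
\newcommand\vs{\varsigma}
\newcommand\CalA{\mathcal A}
\newcommand\CalE{\mathcal E}
\newcommand\CalI{\mathcal I}
\newcommand\CalM{\mathcal M}
\newcommand\CalN{\mathcal N}
\newcommand\tn[1]{|\!|\!|#1|\!|\!|}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\title{Multidimensional stability of strong viscous shock waves in isentropic gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that all sufficiently strong planar shock profiles of the isentropic compressible Navier--Stokes equations are spectrally, and therefore nonlinearly, stable in every dimension $d\ge2$. The result holds for every adiabatic exponent $\gamma>1$ and for a range of constant viscosities that includes Stokes' relation. In particular, such shocks have no galloping, spinning or cellular instability in a periodic duct of any width. The main difficulty is a branch of surface waves that becomes neutral as the Mach number tends to infinity. We show that viscosity damps these waves, using positivity properties of the pressureless flow ahead of the shock. The proof involves no numerical computation.
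\end{abstract}

\tableofcontents

\section{Introduction}

Detonation fronts often lose stability to pulsating or cellular motion. Texier and Zumbrun \cite{TZ1,TZ2} showed that a viscous shock wave also undergoes Hopf bifurcation if a conjugate pair of eigenvalues crosses the imaginary axis. They asked whether such a crossing occurs in physical models, and suggested that ideal gas shocks may have no instability of any kind \cite[\S1.5]{TZ2}. The question has a longitudinal and a transverse part.

The longitudinal, or one-dimensional, part is by now well developed. For isentropic flow, see \cite{MN} for moderate amplitudes, \cite{HLaZ} for the high Mach number limit, and the preprints \cite{P1,P2} for arbitrary amplitudes. For the full ideal gas, see the numerical study \cite{HLyZ1} and Humpherys' proof for strong shocks \cite{Hu}.

Much less is known about transverse perturbations. Inviscid stability was settled by Majda \cite{Ma}. Viscous stability has been reduced to a spectral condition, the uniform Evans condition \cite{ZS,Z1,Z2,N}, which also underlies the vanishing viscosity theory of curved shocks \cite{GMWZ}. To our knowledge, the proofs of multidimensional stability in the literature on systems all require small amplitude; see \cite{FS} for artificial viscosity and \cite{WW,HX,P3} for the Navier--Stokes equations. For strong shocks the evidence is numerical \cite{HLyZ2}.

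In this paper we verify the uniform Evans condition for all sufficiently strong isentropic shocks.

\subsection{Equations and assumptions}

Consider, in $\R^d$ with $d\ge2$,
\begin{equation}\label{NS}
\begin{aligned}
&\rho_t+\Div(\rho U)=0,\\
&(\rho U)_t+\Div(\rho U\otimes U)+\nabla p=\mu\Delta U+\eta\nabla\Div U .
\end{aligned}
\end{equation}
We assume:

\medskip
(A1)\quad $p=a_0\rho^\gamma$, with $a_0>0$ and $\gamma>1$.

\medskip
(A2)\quad $\mu$ and $\eta$ are constants, with $\mu>0$ and $0\le\eta\le\mu$.

\medskip\noindent
Stokes' relation $\eta=(1-2/d)\mu$ satisfies (A2) in every dimension.

By a choice of frame and units, a planar shock may be taken stationary and dependent only on $x=x_1$, with upstream state $(\rho,U)=(1,e_1)$ at $x=-\infty$ and with
\[
\mu+\eta=1,\qquad \tfrac12\le\mu\le1 .
\]
Its profile is $(\rho,U)=(1/v,\,ve_1)$, where $v$ decreases from $1$ to a value $\de\in(0,1)$ according to
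\begin{equation}\label{prof}
w:=-v'=1+p_--v-p,\qquad p=p_+(\de/v)^\gamma .
\end{equation}
Here $p_+=(1-\de)/(1-\de^\gamma)$ and $p_-=\de^\gamma p_+$. The compression ratio is $1/\de$ and the upstream Mach number is $\CalM=(\gamma p_-)^{-1/2}$. Thus $\CalM\to\infty$ exactly when $\de\to0$. From now on $\rho,v,p,w$ refer to the profile.

\subsection{Spectral criteria}

Let $L_{\tilde\xi}$ be the linearized operator about the profile, acting on perturbations with transverse wave vector $\tilde\xi\in\R^{d-1}$. Let $D(\la,\tilde\xi)$ be the associated Evans function \cite{ZS,Z1}. It is analytic in $\la$ and continuous in $\tilde\xi$. For $\Re\la\ge0$ and $(\la,\tilde\xi)\ne0$, its zeros are the $L^2$ eigenvalues of $L_{\tilde\xi}$. The \emph{uniform Evans condition} is the following.

\medskip
(D)\quad (i) $D(\la,\tilde\xi)\ne0$ for $\Re\la\ge0$, $(\la,\tilde\xi)\ne0$.

\hphantom{(D)}\quad (ii) $|D(\la,\tilde\xi)|\ge c(|\la|+|\tilde\xi|)$ for $\Re\la\ge0$ and $(\la,\tilde\xi)$ small, with $c>0$.

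\medskip
We use two known facts about the profiles \eqref{prof}.

\begin{prop}[\cite{Ma,ZS,Z1,Z2,N}]\label{known}
{\rm(a)} Condition {\rm(D)(ii)} holds if the profile is a transversal connection and the inviscid shock is uniformly stable. The latter is true if $\CalM_+^2(\rho_+/\rho_--1)<1$, where $\CalM_+$ is the downstream Mach number.

{\rm(b)} Assume {\rm(D)}, and let $N$ be sufficiently large and $\epsilon>0$. Every sufficiently small perturbation $V_0\in L^1\cap H^N(\R^d)$ of the profile gives a global solution of \eqref{NS}, whose difference $V(t)$ from the profile satisfies
\begin{equation}\label{decay}
\|V(t)\|_{H^N}\le C(1+t)^{-(d-1)/4+\epsilon}\|V_0\|_{L^1\cap H^N}.
\end{equation}
\end{prop}

\subsection{Results}

\begin{theo}\label{main}
For each $\gamma>1$ there is $\CalM_0(\gamma)$ such that, under {\rm(A1)--(A2)} and in every dimension $d\ge2$, each planar shock profile of \eqref{NS} with Mach number $\CalM\ge\CalM_0$ satisfies the uniform Evans condition {\rm(D)}.
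\end{theo}

\begin{cor}\label{nonlinear}
These profiles are nonlinearly asymptotically stable in $\R^d$, with the decay rate \eqref{decay}.
\end{cor}

The corollary follows from Proposition \ref{known}(b). Further consequences are given in Section \ref{applications}.

\subsection{Analysis}

As $\de\to0$ the profile separates into three parts:
\begin{itemize}
\item a pressureless precursor $v\approx1-e^x$ on $x<0$;
\item a layer of width about $\de$, across which the pressure rises from $0$ to $1$;
\item a uniform fluid of density $1/\de$ and sound speed about $\sqrt{\gamma\de}$.
\end{itemize}
The pressureless limit was introduced in one dimension by Humpherys, Lafitte and Zumbrun \cite{HLaZ}. There the dense fluid acts as a rigid wall.

In several dimensions the wall can bend. For $\xi=|\tilde\xi|\ll\de^{-1/2}$ it carries a surface wave with $\la\approx is\sqrt\de\,\xi$, where $s$ is real. The limiting problem is therefore only neutrally stable, along an entire curve of frequencies, and convergence of Evans functions cannot decide the question. Inviscid theory damps this wave at relative order $\sqrt\de$. For $\xi\sim1$, however, viscosity contributes a larger term, of relative order $\de^{1/4}$. Its sign depends on the response of the precursor at all wavelengths.

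We encode this response in four real functions $A_1,A_2,B_1,B_2$ of $\xi$ and determine their signs by comparison arguments (Proposition \ref{steady}). All leading contributions to the damping then have the same sign; see \eqref{damping}. Two further estimates exclude eigenvalues in the other parts of the profile. The first is a coercivity estimate for the precursor, valid at all temporal frequencies and based on a sharp Hardy inequality (Lemma \ref{coercive}). The second shows that the feedback within the pressure layer has gain at most $\pi^2/12+o(1)<1$ (Proposition \ref{short}).

Two of our devices are classical: the effective viscous flux \cite{Ho} and the Lagrangian displacement of a steady flow \cite{FR}.

\subsection{Discussion and open problems}

The theorem does not cover intermediate amplitudes, and we do not estimate $\CalM_0$. The assumption $\gamma>1$ keeps the surface wave strictly subsonic. The assumption $\eta\le\mu$ is used in both estimates on the precursor, and we make no claim for larger bulk viscosity. The full ideal gas has bounded compression ratio, so its strong shock limit is of a different kind and is not treated here.

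\medskip
{\bf Plan of the paper.} Section \ref{linear} sets up the eigenvalue problem, and Section \ref{high} treats very high frequencies. Section \ref{precursor} studies the precursor. In Section \ref{reduction} we reduce the remaining problem to approximate algebraic relations at the wall, and in Section \ref{proof} we show that these have no solution. Section \ref{applications} gives applications.

\section{The linearized equations}\label{linear}

Throughout, $\de$ is small and $L=\log(1/\de)$. Constants $C,c>0$ depend only on $\gamma$. We write
\[
f\lesssim g\quad\text{if}\quad f\le CL^Cg .
\]
The symbols $O$, $o$ and $\asymp$ carry no logarithms.

\subsection{Profile estimates}

Let $K$ be a large absolute constant, to be fixed in Lemma \ref{right}. Translate the profile so that $v(0)=\de(1+\de^K)$. Put
\[
\tilde p=p-p_-,\qquad W=1-v=w+\tilde p,\qquad \rho_0=(1-e^x)^{-1}\quad(x<0).
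\]
We have $\rho'=\rho^2w$, $p'=\gamma p\rho w$, $w'=w-p'$, and $p\le C\de\rho$.

\begin{lem}\label{profile}
For $x<0$,
\begin{gather}
\int_x^0\rho\le CL+2|x|,\qquad \rho\lesssim\min(\de^{-1},\rho_0),\label{pr1}\\
|W-e^x|\lesssim\de e^{3x/4},\qquad |\rho-\rho_0|\lesssim\de e^{3x/4}\rho\rho_0 .\label{pr2}
\end{gather}
For $x\ge0$ we have $v-\de+w\le C\de^Ke^{-m/2}$, where $m=\int_0^x\rho$.
\end{lem}

\begin{proof}
As a function of $v$, $w$ is concave and vanishes at $\de$ and $1$. It is bounded below at $2\de$ and at $1/2$. Hence
\begin{equation}\label{wlow}
w\ge c\min\{1,(v-\de)/\de,1-v\}.
\end{equation}
Since $\rho\,dx=-dv/(vw)$, the first bound in \eqref{pr1} follows. The second follows from $|x|\rho(x)\le\int_x^0\rho$.

Next, $W'/W=1-\tilde p/W$ and $0\le\tilde p/W\le\gamma p\le C\de\rho$. So $W=e^x\exp O(\de(L+|x|))$, which gives \eqref{pr2}. For $x\ge0$ we have $\pa_m(v-\de)=-vw=-(\gamma+o(1))(v-\de)$.
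\end{proof}

\subsection{The eigenvalue problem}

By rotation we may take $\tilde\xi=(\xi,0,\dots,0)$ with $\xi\ge0$. Write $\pa=\pa_x$, $\nabla=(\pa,i\xi)$, $\nabla^\perp=(-i\xi,\pa)$ and $\Delta=\pa^2-\xi^2$. We always assume $\Re\la\ge0$ and $(\la,\xi)\ne0$.

Velocity components beyond the first two lie in the kernel of $\rho\la+\pa-\mu\Delta$, and vanish by the $L^2$ energy identity. Let $u=(a,b)$ be the remaining velocity perturbation and $\rho\sigma$ the density perturbation. Then $j=\sigma+\rho a$ is the perturbation of the mass flux, and
\begin{equation}\label{eig}
\begin{aligned}
&(\la+v\pa)\sigma+\rho wa+\Div u=0,\\
&(\rho\la+\pa)u-wje_1+\nabla(\gamma p\sigma)=\mu\Delta u+\eta\nabla\Div u .
\end{aligned}
\end{equation}
In terms of the effective flux $F=\gamma p\sigma-\Div u$ and the vorticity $\omega=b'-i\xi a$,
\begin{gather}
(\la+v\pa+\gamma p)\sigma=F-\rho wa,\label{sigma}\\
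\nabla F-\mu\nabla^\perp\omega=wje_1-(\rho\la+\pa)u.\label{CR}
\end{gather}

At either endstate, the exponents of shear modes $e^{\ell x}$ and acoustic modes $e^{\kappa x}$ satisfy
\begin{equation}\label{roots}
\mu(\ell^2-\xi^2)=\rho\la+\ell,\qquad
v(\kappa^2-\xi^2)=\frac{\vs^2}{\vs+\gamma p},\quad \vs=\la+v\kappa .
\end{equation}
Neither equation has an imaginary root. By continuation from large real $\la$, each has exactly one root with positive real part.

At the upstream state, taking real parts shows that no root has real part $3/4$. Thus these two roots have real part greater than $3/4$, and eigenfunctions are $O(e^{3x/4})$ as $x\to-\infty$. We may therefore use the inner product and norm
\[
\langle f,g\rangle=\int e^{-x}f\bar g\,dx,\qquad \|f\|^2=\langle f,f\rangle .
\]
The integral is over $\R$ in Section \ref{high} and over $(-\infty,0)$ afterwards.

\subsection{Displacement variables}

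Define $X$ and $\zeta$, vanishing at $-\infty$, and $\theta$ by
\begin{equation}\label{Xdef}
(\la+v\pa+w)X=a,\qquad(\la+v\pa)\zeta=i\xi b,\qquad\theta=X'+\zeta .
\end{equation}
Thus $X$ is the normal displacement of a particle and $\theta$ its dilatation. We have $(\la+v\pa)(\rho X)=\rho a$ and $(\la+v\pa)j=\la\rho a-i\xi b$. It follows that
\begin{equation}\label{Jdef}
J:=vj=\la X-v\zeta=a-wX-v\theta,\qquad \gamma p\sigma=-p'X-\gamma p\theta .
\end{equation}
Differentiating the equation for $X$ gives
\begin{equation}\label{theta}
(\la+v\pa+\gamma p)\theta=-F-wX .
\end{equation}

\section{High-frequency estimates}\label{high}

We begin with two transport bounds:
\begin{equation}\label{transport}
\|f\|\le2\|(\la+v\pa+\gamma p)f\|,\qquad \|wX\|\le2\|a\| .
\end{equation}
For the first, pair with $f$ and use $\gamma p+(v+w)/2\ge1/2$. For the second, pair the equation for $X$ with $(v+w)X$. Since $v(v+w)$ is decreasing, this gives $\|(v+w)X\|\le2\|a\|$.

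\subsection{High temporal frequencies}

\begin{prop}\label{fast}
There is no eigenvalue with $\Re\la\ge0$ and $|\la|\ge\de^{-1/2}$.
\end{prop}

\begin{proof}
Let $\CalE^2=\|\nabla u\|^2+|\la|\,\|\sqrt\rho\,u\|^2$. Pair the momentum equation with $u$ and take the modulus. Since $|\la|$ is large, lower-order terms are absorbed, and
\[
\CalE+\|F\|\le C\|\sigma\| .
\]
Multiply \eqref{CR} by $v$. The result is a constant-coefficient elliptic system for $(vF,v\omega)$, with bounded commutator coefficients. Hence
\[
\|vF'\|\le C(|\la|\,\|u\|+\|\sigma\|)\le C|\la|^{1/2}\|\sigma\| .
\]
Put $f=F-\rho wa$. We have $v(\rho wa)'=wa'+(w+v-\gamma p)\rho wa$ and $\|\rho a\|\le(\de|\la|)^{-1/2}\CalE$. Applying \eqref{transport} to $\sigma-f/\la$, and using \eqref{sigma}, we get
\[
\|\sigma\|\le C|\la|^{-1}(\|f\|+\|vf'\|)
\le C\big(|\la|^{-1/2}+\de^{-1/2}|\la|^{-3/2}\big)\|\sigma\|\le C\de^{1/4}\|\sigma\| .
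\]
So $\sigma=0$, and then $u=0$.
\end{proof}

\subsection{Short transverse waves}

\begin{prop}\label{short}
There is no eigenvalue with $\Re\la\ge0$, $|\la|\le\de^{-1/2}$ and $\xi\ge\de^{-7/8}$.
\end{prop}

\begin{proof}
Put $\Lambda=1+(1+|\la|)/(\de\xi)$, so that $\Lambda/\xi\le C\de^{1/4}$. By \eqref{sigma} and \eqref{transport},
\[
\|\sigma\|+\|wj\|\le C(\|F\|+\|u\|/\de).
\]
The weight replaces $\pa$ by $\pa+\frac12$ in the symbol of \eqref{CR}, which is harmless for $\xi\ge1$. Taking Fourier transforms and absorbing $C\|F\|/\xi$, we obtain $\|F\|+\|\omega\|\le C\Lambda\|u\|$. By \eqref{theta} and \eqref{transport}, also $\|\theta\|\le C\Lambda\|u\|$.

Let $Q=\int e^{-x/2}p'|X|\,dx$, and solve $\Delta\Phi=-p'X$ with the kernel $e^{-\xi|x|}/(2\xi)$. Then
\[
|\Phi'(x)|\le\tfrac12Qe^{x/2},\qquad\|\nabla\Phi\|\le C\xi^{-1/2}Q .
\]
By \eqref{Jdef}, the field $\tilde u=u-\nabla\Phi$ has divergence $-F-\gamma p\theta$ and curl $\omega$. Thus $\|\tilde u'\|+\xi\|\tilde u\|\le C\Lambda\|u\|$. This gives first $\|u\|\le C\xi^{-1/2}Q$, and then $|\tilde u(x)|\le C(\Lambda/\xi)Qe^{x/2}$. Consequently
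\[
|a(x)|\le(\tfrac12+o(1))Qe^{x/2}.
\]
Since $|X(x)|\le v(x)\int_{-\infty}^x\rho^2|a|$, we conclude that
\begin{equation}\label{gain}
Q\le(\tfrac12+o(1))\,IQ,\qquad
I=\iint_{x'<x}\rho(x')^2\,v(x)p'(x)\,e^{(x'-x)/2}\,dx'\,dx .
\end{equation}

The part of $I$ with $v(x')\ge\frac12$ is at most $8\int v\,dp\le C\de L$. In the remaining part we drop the exponential. As $dp/d\rho$ increases and $1/\rho$ decreases, Chebyshev's integral inequality gives
\[
\int_{x'}^\infty v\,dp\le(p_+-p)\,\frac{\log(\rho_+/\rho)}{\rho_+-\rho},
\]
with $\rho_+=1/\de$ and the right side evaluated at $x'$. Also $\rho^2dx'=d\rho/w$. By \eqref{wlow}, $(p_+-p)/w=1+(v-\de)/w\le1+Cv$ for $v\le\frac12$. Setting $t=\de\rho$, we find
\[
I\le\int_{2\de}^1\frac{\log(1/t)}{1-t}\Big(1+\frac{C\de}t\Big)dt+o(1)=\frac{\pi^2}6+o(1).
\]
Since $\pi^2/12<1$, \eqref{gain} forces $Q=0$. Hence $u$, $F$ and $\sigma$ vanish.
\end{proof}

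\section{Estimates for the precursor}\label{precursor}

Until the end of Section \ref{exclusion}, we assume
\begin{equation}\label{range}
\la=i\tau,\qquad0\le\tau\le\de^{-1/2},\qquad0\le\xi\le\de^{-7/8},
\end{equation}
and write
\[
k=1+\xi,\qquad n=k+|\la|,\qquad \la_1=\frac\la{1+\la},\qquad z=\frac\la\de .
\]
Note that $\de n\le C\de^{1/8}$.

On $(-\infty,0)$ define
\[
\|f\|_\rho=\|\sqrt\rho f\|,\qquad\|f\|_\sharp=\|f\|+\sup e^{-x/2}|f|,\qquad\CalI f(x)=\int_{-\infty}^x\rho|f| .
\]
By \eqref{pr1}, the bound $p^2\le C\de\rho$, and the inequalities of Cauchy--Schwarz and Hardy,
\begin{equation}\label{tools}
\|\CalI f\|_\sharp\lesssim\|f\|_\rho\lesssim\|f\|_\sharp,\qquad
\|\CalI f\|\lesssim\|f\|,\qquad \|pf\|\le C\sqrt\de\,\|f\|_\rho .
\end{equation}

\subsection{The pressureless operator}

For $\xi>0$ define $y$ by $i\xi b=\xi^2y$. The transverse momentum equation becomes
\[
(\rho\la+\pa-\mu\pa^2+\xi^2)y=\gamma p\sigma-\eta a' .
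\]
For $\xi=0$ we have $b=0$, and we define $y$ by this equation. The operator is invertible on $L^2(\R)$, being injective and Fredholm of index zero, and $y=O(e^{3x/4})$ at $-\infty$.

In terms of
\[
G=a+F,\qquad\Sigma=y-\mu(y'+a),
\]
the momentum equations read
\begin{equation}\label{GS}
G'=-\xi^2(y-\Sigma)-\rho\la a+wj,\qquad\Sigma'=F-\rho\la y .
\end{equation}

The normal velocity $a$ changes rapidly across the pressure layer. We remove this change by setting
\[
\alpha=a+\tilde pX,\qquad h=\tilde p(\theta-\zeta)-\gamma p\theta .
\]
Then, by \eqref{Xdef} and \eqref{Jdef},
\begin{gather}
(\la+v\pa+W)X=\alpha,\qquad(\la+v\pa)\zeta=\xi^2y,\label{Xalpha}\\
F=-\alpha'-\xi^2y+h,\qquad \rho\la a-wj=\rho\la(\alpha-WX)+w\zeta .\label{Falpha}
\end{gather}

For an arbitrary pair $\phi=(\alpha,y)$ on $(-\infty,0]$, define $X$ and $\zeta$ by \eqref{Xalpha}, and set
\[
\CalA\phi=\begin{pmatrix}
\alpha'-\alpha''+\mu\xi^2\alpha-\eta\xi^2y'+\rho\la(\alpha-WX)+W\zeta\\
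y'-\mu y''+\xi^2y+\eta\alpha'+\rho\la y
\end{pmatrix}.
\]
For an eigenfunction, \eqref{GS} says exactly that
\begin{equation}\label{forced}
\CalA\phi=\big((\tilde pX-h)'+\mu\xi^2\tilde pX+\tilde p\zeta,\ \ h-\mu(\tilde pX)'\big).
\end{equation}
The \emph{steady limit} $\CalA^0$ is obtained from $\CalA$ by setting $\la=0$ and replacing $W\zeta$ by $\xi^2e^x\int_{-\infty}^x\rho_0y$.

We use the energy norm
\[
\tn\phi^2=\sum_{f\in\{\alpha,\,ky\}}\big(\|f'\|^2+k^2\|f\|^2+|\la|\,\|f\|_\rho^2\big).
\]
The pairing of $(f_1,f_2)$ with $\phi$ is $\langle f_1,\alpha\rangle+(\xi^2+c_0)\langle f_2,y\rangle$, where $c_0>0$ is a small constant. We write $\tn\cdot_*$ for the dual norm, taken over test pairs that vanish at $x=0$.

Sobolev's inequality gives $\|\alpha\|_\sharp+k\|y\|_\sharp\le Ck^{-1/2}\tn\phi$. Moreover $|X|\le\CalI\alpha$ and $|\zeta|\le\xi^2\CalI y$. So \eqref{tools} yields
\begin{equation}\label{low}
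\|\alpha\|_\rho+k\|y\|_\rho+\|X\|_\sharp\lesssim\frac{\tn\phi}{\sqrt n},\qquad
\|\zeta\|_\sharp\lesssim\frac{\xi^2}k\frac{\tn\phi}{\sqrt n},\qquad\|\zeta\|\lesssim\tn\phi .
\end{equation}
In particular $\tn{\CalA\phi}_*\lesssim\tn\phi$.

\subsection{Coercivity}

\begin{lem}\label{coercive}
If $\phi(0)=0$, then $\tn\phi\lesssim\tn{\CalA\phi}_*$. The same holds for $\CalA^0$, with $\la=0$ in the norms.
\end{lem}

\begin{proof}
By density we may take $\phi\in C_c^\infty(-\infty,0)$. We first estimate the real part of $\CalA\phi$ tested against $(\alpha,\xi^2y)$. Put $A=e^{-x/2}\alpha$ and $B=\xi e^{-x/2}y$, and let $|\cdot|_2$ be the unweighted norm. Define
\begin{align*}
E&=\|\alpha'\|^2=|A'|_2^2+\tfrac14|A|_2^2,\\
R&=\mu\xi^2|A|_2^2+\mu|B'|_2^2+(\tfrac12-\tfrac\mu4)|B|_2^2 .
\end{align*}

(Local terms.) Since $\la$ is imaginary and $2\eta\le1$, these contribute
\begin{equation}\label{local}
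E+R+\xi^2|B|_2^2+2\eta\xi\Re\int A'\bar B\ \ge\ \tfrac23E+R+\tfrac14\xi^2|B|_2^2 .
\end{equation}

(The term in $X$.) We claim that
\begin{equation}\label{Xterm}
\Re\langle\rho\la WX,\alpha\rangle\le(\tfrac12+o(1))E,\qquad|\langle\rho\la WX,\alpha\rangle|\lesssim E .
\end{equation}
Let $\chi=\alpha-\la X$. Then $\rho\la WX=(\rho-1)(\alpha-\chi)$ and
\[
\chi'+\rho\la\chi+(\rho-1)\chi=\alpha'+(\rho-1)\alpha .
\]
Let $\chi_0$ solve the same equation with $\rho-1$ replaced by $\rho_0-1$, keeping the term $\rho\la$.

Use the variable $t=e^x\in(0,1)$, and put
\[
P=\alpha_t+\frac\alpha{1-t},\qquad H=\int_0^1\frac{|\alpha|^2}{t(1-t)}\,dt,\qquad\psi=\frac{\chi_0}{1-t}.
\]
Integration by parts gives
\begin{equation}\label{hardy}
\int_0^1|\alpha_t|^2dt=\int_0^1|P|^2dt=E,\qquad\int_0^1|P-\alpha/t|^2dt=E-2H .
\end{equation}
The equation for $\chi_0$ gives $(1-t)(|\psi|^2)_t=2\Re\bar\psi P$, so that $\int|\psi|^2dt=2\Re\int\bar\psi P\,dt$. Therefore
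\begin{align*}
\Re\langle(\rho_0-1)(\alpha-\chi_0),\alpha\rangle
&=H+\Re\int\bar\psi\,(P-\alpha/t)\,dt-\tfrac12\int|\psi|^2dt\\
&\le H+\tfrac12(E-2H)=\tfrac12E .
\end{align*}

By Cauchy--Schwarz, $|\alpha|+|\chi_0|\le C\sqrt{Et(1-t)}$. Hence, by Lemma \ref{profile},
\[
|\chi-\chi_0|(x)\le\int_{-\infty}^x|\rho-\rho_0|\,|\alpha-\chi_0|\lesssim\sqrt{\de E}\,e^x .
\]
Replacing $(\rho_0,\chi_0)$ by $(\rho,\chi)$ thus changes the form by $\lesssim\sqrt\de\,E$. The same pointwise bounds control its modulus. This proves \eqref{Xterm}.

(The term in $\zeta$.) We use $|\zeta|\le\xi^2\CalI y$. As above, replacing $(\rho,W)$ by $(\rho_0,e^x)$ costs $\lesssim\sqrt\de\,R$. With $V=\rho_0-1$, Fubini and Cauchy--Schwarz give
\[
|\langle W\zeta,\alpha\rangle|\le\xi|A|_2\int\sqrt V\,|B|\,dx+o(R).
\]
The inequality $E\ge2H$ from \eqref{hardy}, applied to $\xi y$, says that $|B'|_2^2+\frac14|B|_2^2\ge2\int V|B|^2$. Also
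\[
\beta^2:=\int_{-\infty}^0\frac{V\,dx}{2V+\frac12}=\frac23\log4<1 .
\]
Hence $\int\sqrt V|B|\le\beta(|B'|_2^2+\frac34|B|_2^2)^{1/2}$. Since $4\mu^2\ge1$ and $\mu(2-\mu)\ge\frac34$, Young's inequality gives
\[
|\langle W\zeta,\alpha\rangle|\le(\beta+o(1))R .
\]

(Conclusion.) Together with \eqref{local} and \eqref{Xterm}, this bounds the real part below by $c(E+R+\xi^2|B|_2^2)$. Add $c_0$ times the second component of $\CalA\phi$ tested against $y$. For $c_0$ small, the sum controls $\tn\phi^2$ apart from the terms in $|\la|$. Those terms are controlled by the imaginary part, using the second bound in \eqref{Xterm}.

For $\CalA^0$ the term in $X$ and the replacement errors are absent.
\end{proof}

\subsection{The steady response}

For $\xi>0$ let $q$ and $q_1$ be the positive roots of $q^2-q/\mu=\xi^2$ and $q_1^2-q_1=\xi^2$. Put
\[
r=q-1/\mu=\xi^2/q,\qquad r_1=q_1-1=\xi^2/q_1 .
\]
Then $q\asymp k$ and $q_1\le q\le2q_1$. Consequently $0\le r_1-r\le\min(r,1)$.

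For a solution $\phi^0=(\alpha^0,y^0)$ of $\CalA^0\phi^0=0$, put
\[
G^0=\alpha^0-(\alpha^0)'-\xi^2y^0,\qquad\Sigma^0=y^0-\mu((y^0)'+\alpha^0).
\]

\begin{prop}\label{steady}
Let $\xi>0$. For any prescribed $\phi^0(0)$ there is a finite-energy solution of $\CalA^0\phi^0=0$. At $x=0$ it satisfies
\[
\alpha^0+A_1\Sigma^0+A_2\xi^2y^0=0,\qquad G^0=\xi^2(B_1\Sigma^0-B_2y^0),
\]
with real coefficients obeying
\begin{equation}\label{signs}
1\le A_1\le\frac73,\qquad\frac1q\le A_2\le\frac4{3q},\qquad0\le B_1\le\frac1q,\qquad\frac1q\le B_2\le\frac2q .
\end{equation}
Moreover $\xi B_1\to1$ as $\xi\to\infty$.
\end{prop}

\begin{proof}
(Reformulation.) Put $S=-\Sigma^0$, $Y=-y^0$ and $Z=S-Y$. For exponentially decaying functions, $\CalA^0\phi^0=0$ is equivalent to
\begin{equation}\label{SZ}
S'-S''+\xi^2S=f,\qquad \frac{Z'}\mu-Z''+\xi^2Z=f,\qquad f=\xi^2e^x\int_{-\infty}^x\rho_0Y,
\end{equation}
with $\alpha^0=S+\xi^2\int_{-\infty}^xY$. One has $(G^0)'=f-\xi^2Z$, and $\int f=\xi^2\int Y$ by Fubini.

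Test the first equation with $1$ and $e^{r_1x}$, and the second with $1$ and $e^{rx}$. This gives
\begin{gather}
\alpha^0(0)=S(0)+\int f,\qquad G^0(0)=-rZ(0)+\int e^{rx}f,\label{tests}\\
\int(1-e^{rx}+e^{r_1x})f=r_1S(0)-rZ(0)=:c_* .\label{cstar}
\end{gather}
We now construct two solutions with $Y\ge0$, and hence $f\ge0$. Solution I has $(S,Y)(0)=(1,0)$, and solution II has $(S,Y)(0)=(0,1)$.

(Solution I.) Consider functions $g$ with $g(-\infty)=0$ and $0\le g'\le e^x$. They form a compact convex set in the uniform norm. Given such a $g$, put $f=\xi^2e^xg$, and let $S$ be the bounded solution of the first equation with $S(0)=1$.

The maximum principle gives $0\le S\le e^x$. Also $S'(0)=q_1-\int e^{r_1x}f\ge1$ and $f'\ge0$. So the maximum principle applied to $S'$ gives $S'\ge0$.

Let $Y$ be the bounded solution of
\[
Y'/\mu-Y''+\xi^2Y=(\eta/\mu)S',\qquad Y(0)=0 .
\]
Then $Y\ge0$. Integrating from $-\infty$ gives $Y/\mu-Y'\le(\eta/\mu)e^x$, whence
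\[
Y\le e^x-e^{x/\mu}\le e^x(1-e^x).
\]
So $\int_{-\infty}^x\rho_0Y$ belongs to our set, and it depends continuously on $g$. Schauder's theorem gives solution I.

(Solution II.) Seek a solution of \eqref{SZ} as a series in $e^{(q+i)x}$, $i=0,1,\dots$, starting with $(S_0,Y_0,Z_0)=(0,1,-1)$. For $i\ge1$ and $t=q+i$ the coefficients satisfy
\[
f_i=\frac{\xi^2(Y_0+\dots+Y_{i-1})}{t-1},\qquad
S_i=\frac{-f_i}{t^2-t-\xi^2},\qquad Z_i=\frac{-f_i}{t^2-t/\mu-\xi^2}.
\]
Both of the last two denominators are positive, and the second is no larger than the first. By induction, $Y_i\ge0$ and $S_i\le0$.

For fixed $\xi$, $Y_i$ is $O(i^{-4})$ times the sum of its predecessors. So $\sum Y_i<\infty$ and $S_i,Z_i=O(i^{-3})$, and the series converge in $C^1(-\infty,0]$. This solution has $Y>0$ and $S(0)\le0$. Adding $|S(0)|$ times solution I and normalizing gives solution II.

(The bounds.) Let $\phi^0$ be a linear combination of I and II. By \eqref{tests}, the stated relations hold with
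\begin{align*}
A_1&=1+\int f_{\rm I},&\xi^2A_2&=\int f_{\rm II},\\
\xi^2B_1&=r-\int e^{rx}f_{\rm I},&\xi^2B_2&=r+\int e^{rx}f_{\rm II}.
\end{align*}
As $A_1\ne0$, every boundary value $\phi^0(0)$ is attained.

Since $r\le r_1\le2r$, the weight in \eqref{cstar} lies between $\max(\frac34,e^{rx})$ and $1$. Thus, when $f\ge0$,
\[
c_*\le\int f\le\tfrac43c_*,\qquad0\le\int e^{rx}f\le c_* .
\]
For solution I, $c_*=r_1-r\le\min(r,1)$. For solution II, $c_*=r$. All the claims follow.
\end{proof}

\section{Reduction to the wall}\label{reduction}

Consider an eigenfunction with frequencies in the range \eqref{range}, and put
\[
\CalN=|\alpha(0)|+k|y(0)| .
\]

\subsection{Upstream relations}

\begin{lem}\label{left}
We have $\tn\phi\lesssim\sqrt n\,\CalN$ and $\|\theta\|_\sharp\lesssim n\CalN$. At $x=0$,
\begin{equation}\label{rough}
|G|+k|\Sigma|\lesssim n\CalN,\qquad|J-\la_1\alpha|\lesssim\de(\xi^2/k+|\la|)\CalN .
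\end{equation}
Suppose in addition that $|\la|\le\de^{1/16}k$, and put $\eps=\de+\sqrt{\de\xi}+|\la|/k$. Then, at $x=0$,
\begin{align}
|\alpha+A_1\Sigma+A_2\xi^2y|&\lesssim\eps\CalN,\label{L1}\\
|G+J-\xi^2(B_1\Sigma-B_2y)|&\lesssim\eps(\xi+|\la|)\CalN.\label{L2}
\end{align}
For $\xi=0$ we take $A_1=1$, and the other coefficients do not appear.
\end{lem}

\begin{proof}
(A priori bounds.) Put $\CalN_*=n^{-1/2}\tn\phi$. We use the trace inequality
\begin{equation}\label{trace}
e^{-x/2}|f(x)|\le C\sqrt n\,\|f\|+e^{-x/2}\int_{x-1/n}^x|f'| .
\end{equation}
By \eqref{tools} and \eqref{low},
\[
\|h\|+k\|\tilde pX\|\lesssim\sqrt\de\,(\|\theta\|_\sharp+n\CalN_*).
\]
Apply \eqref{trace} to $G$, using \eqref{GS}, \eqref{Falpha} and \eqref{low}. This gives
\[
\|G\|_\sharp\lesssim n\CalN_*+\sqrt{\de n}\,\|\theta\|_\sharp .
\]
On the other hand, \eqref{theta} gives $|\theta|\le\CalI(G-a+wX)$, so $\|\theta\|_\sharp\lesssim\|G\|_\sharp+\CalN_*$. As $\de n\le C\de^{1/8}$, it follows that
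\begin{equation}\label{hsmall}
\|G\|_\sharp+\|\theta\|_\sharp\lesssim n\CalN_*,\qquad\|h\|+k\|\tilde pX\|\lesssim\sqrt{\de n}\,\tn\phi .
\end{equation}
Applying \eqref{trace} to $k\Sigma$ now gives $k|\Sigma(0)|\lesssim n\CalN_*$.

By \eqref{forced} and \eqref{hsmall}, $\tn{\CalA\phi}_*\lesssim\sqrt{\de n}\,\tn\phi$. The function $e^{nx}\phi(0)$ has energy norm $\lesssim\sqrt n\,\CalN$. Lemma \ref{coercive}, applied to $\phi-e^{nx}\phi(0)$, therefore yields $\CalN_*\lesssim\CalN$.

The bound on $J$ follows from the identity
\[
J-\la_1\alpha=\la_1v(X-\theta+\zeta)-v\zeta
\]
and the inequality $n|\la_1|\le C(\xi^2/k+|\la|)$.

(Comparison with the steady problem.) Now let $|\la|\le\de^{1/16}k$. Then $n\asymp k$, and the terms in $|\la|$ in the energy norm are negligible. Put $\eps_1=\sqrt{\de k}+|\la|/k$. We claim that
\[
\tn{(\CalA-\CalA^0)\phi}_*\lesssim\eps_1\sqrt k\,\CalN .
\]
For the terms containing $\rho\la$ this follows from \eqref{low}. For the remaining term write
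\[
\zeta-\xi^2\int_{-\infty}^x\rho_0y=\xi^2\int_{-\infty}^x(\rho-\rho_0)y-\la\int_{-\infty}^x\rho\zeta .
\]
Lemma \ref{profile} gives $\int_{-\infty}^x|\rho-\rho_0|\lesssim\log(1+\de/|x|)$ for $-1\le x<0$, and this function has $L^2$ norm $O(\sqrt\de)$. With \eqref{pr2} and \eqref{tools} we get
\begin{equation}\label{zetadiff}
\Big\|W\zeta-\xi^2e^x\int_{-\infty}^x\rho_0y\Big\|+\|\tilde p\zeta\|\lesssim(k\sqrt\de+|\la|\sqrt k)\CalN ,
\end{equation}
which proves the claim.

For $\xi>0$, let $\phi^0$ be the steady solution with $\phi^0(0)=\phi(0)$. Lemma \ref{coercive} for $\CalA^0$ gives
\[
\tn{\phi-\phi^0}\lesssim\eps_1\sqrt k\,\CalN .
\]

If $\xi\ge1$, apply \eqref{trace} to $G-G^0$ and to $k(\Sigma-\Sigma^0)$, using \eqref{GS}, \eqref{hsmall} and \eqref{zetadiff}. Both are $\lesssim\eps_1k\CalN$ at $x=0$, and so is $J$. As $\eps_1\asymp\eps$ in this case, \eqref{L1} and \eqref{L2} follow from Proposition \ref{steady}.

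If $\xi\le1$, we use conservation. The momentum flux $T=G+J+\mu\xi^2y$ satisfies
\begin{equation}\label{T}
T'=-\rho\la J-\xi^2(y+\mu a).
\end{equation}
Integrating this equation and the equation for $\Sigma$ over $(-\infty,0)$ gives
\begin{align*}
T(0)&=-\xi^2\int(y+\mu\alpha)+\mu\xi^2\int\tilde pX-\la\int\rho J,\\
\Sigma(0)&=-\alpha(0)-\xi^2\int y+\int h-\la\int\rho y .
\end{align*}
The steady quantities $G^0+\mu\xi^2y^0$ and $\Sigma^0$ satisfy the same identities without the last two terms of each. We have $\int(|h|+|\tilde pX|)\lesssim\de\CalN$, and $\int\rho|J|\lesssim(|\la|+\xi^2)\CalN$ by \eqref{Jdef}. Hence, at $x=0$,
\[
|G+J-G^0|\lesssim(\eps_1\xi^2+|\la|^2)\CalN,\qquad|\Sigma-\Sigma^0|\lesssim(\eps_1\xi^2+\de+|\la|)\CalN .
\]
These imply \eqref{L1} and \eqref{L2}. For $\xi=0$ the two integrated identities give the result directly.
\end{proof}

If $\CalN=0$, the eigenfunction vanishes on $x\le0$, and hence everywhere. We therefore normalize $\CalN=1$.

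\subsection{Downstream relations}

Put $g=\gamma p_+=\gamma+O(\de)$. Let $\ell$ and $\kappa$ be the roots of \eqref{roots} with positive real part at the downstream state:
\begin{equation}\label{droots}
\mu(\ell^2-\xi^2)=z+\ell,\qquad\kappa^2-\xi^2=(z+\kappa)\frac{\vs}{\vs+g},\qquad\vs=\de(z+\kappa).
\end{equation}
Explicitly, $\ell=\frac1{2\mu}+\big(\frac1{4\mu^2}+\xi^2+\frac z\mu\big)^{1/2}$. Also $|\vs+g|\ge\max(|\vs|,g)$, since $\Re\vs\ge0$. These facts give
\begin{equation}\label{rootbds}
\begin{gathered}
\Re\ell\ge q,\qquad\Im\ell\ge0,\qquad|\ell|\asymp k+|z|^{1/2},\\
|\kappa|\le C(\xi+|z\la_1|^{1/2}),\qquad|\vs|\le C(|\la|+\de\xi).
\end{gathered}
\end{equation}

\begin{lem}\label{right}
Let $\varrho=\min(1,|\la|+\xi)$. If $K$ is large enough, then at $x=0$
\begin{align}
G+\ell\Sigma&=(z+\ell)y+O(\de^5),\label{R1}\\
\kappa G+\xi^2\Sigma&=(z+\kappa)\tilde J+O(\de^5\varrho^2),\label{R2}
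\end{align}
where $\tilde J=J+\de\vs\theta/(\vs+g)$. Moreover,
\begin{equation}\label{kin}
|J-\la_1\alpha|+|\tilde J-\la_1\alpha|\lesssim\de(\xi^2/k+|\la|+\de\xi).
\end{equation}
\end{lem}

\begin{proof}
Estimate \eqref{kin} follows from Lemma \ref{left} and $|\vs/(\vs+g)|\le C(|\la_1|+\de\xi)$.

(Growth on $x\ge0$.) In the mass variable $m$ the equations are \eqref{Xdef} together with
\begin{equation}\label{msys}
\begin{aligned}
a_m&=v(a-G-\xi^2y-\gamma p\theta)-\gamma pwX,&\mu y_m&=v(y-\Sigma-\mu a),\\
G_m&=-\la a-v\xi^2(y-\Sigma)+wJ,&\Sigma_m&=v(G-a)-\la y,\\
\theta_m&=-(\la+\gamma p)\theta+a-G-wX.
\end{aligned}
\end{equation}
Let $\iota=(\de n)^{1/3}$ and
\[
Q=(n/\iota)(|a|+k|y|)+|G|+k|\Sigma|+\iota|\theta|+|\zeta|+|X| .
\]
Since $\la$ is imaginary and $w\le C\de^K$, these equations give $Q_m\le C\iota Q$. By Lemma \ref{left}, therefore, $Q\le\de^{-2}e^{m/4}$ for $m\ge0$.

Using also \eqref{low}, \eqref{Xdef} and \eqref{Jdef}, we get $|\zeta|\le\de^{-C_1}\varrho^2e^{m/4}$ and $|J|\le\de^{-C_1}\varrho\,e^{m/4}$. Here and below $C_1$ denotes an absolute constant independent of $K$.

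(Growing components.) Define
\[
W_1=G+\ell\Sigma-(z+\ell)y,\qquad
W_2=\kappa G+\xi^2\Sigma-(z+\kappa)J-\de(\kappa^2-\xi^2)\theta .
\]
Take $(J,T,\Sigma,y,\theta)$ as unknowns, with $a=J+v\theta+wX$ and $G=T-J-\mu\xi^2y$. They obey \eqref{T}, the corresponding equations in \eqref{msys}, and
\[
J'=\la\theta-\xi^2y+w\zeta .
\]
If $(v,w,p)$ is replaced by $(\de,0,p_+)$, direct substitution using \eqref{droots} gives $W_1'=\ell W_1$ and $W_2'=\kappa W_2$.

For the true coefficients, Lemma \ref{profile} shows that each equation has an additional term of size at most $\de^{K-C_1}e^{-m/4}$. In the equations for $J$ and $T$ this term carries a further factor $\varrho$. In $W_2$ the coefficients of $J$ and $T$ are $O(\de^{-C_1}\varrho)$, and the other coefficients are $O(\de^{-C_1}\varrho^2)$. Thus
\[
|W_1'-\ell W_1|+\varrho^{-2}|W_2'-\kappa W_2|\le\de^{K-C_1}e^{-m/4}.
\]
Both $W_1$ and $W_2$ tend to zero at $+\infty$; for $\theta$ this uses \eqref{Jdef} and the at most linear growth of $X$. Integrating from $+\infty$ and taking $K>C_1+5$ proves the lemma.
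\end{proof}

\section{Stability analysis}\label{proof}

\subsection{Exclusion of imaginary eigenvalues}\label{exclusion}

\begin{prop}\label{axis}
For $\de$ sufficiently small there is no eigenvalue in the range \eqref{range} with $(\la,\xi)\ne0$.
\end{prop}

\begin{proof}
Suppose that there is a sequence of eigenvalues with $\de\to0$, where $\mu\in[\frac12,1]$ may vary. We pass to subsequences freely. All quantities are evaluated at $x=0$, and
\begin{equation}\label{norm}
|\alpha|+k|y|=1 .
\end{equation}

\emph{Case 1: $|\la|\ge\de^{1/16}k$.} Here $n|z|^{-1/2}\le C\de^{3/16}$, $|\ell|+|\kappa|\le C|z|^{1/2}$ and $|\la_1|\ge c\de^{1/16}$. Inserting \eqref{rough} and \eqref{kin} into \eqref{R1} and \eqref{R2} gives
\[
k|y|+|\la_1\alpha|\lesssim n|z|^{-1/2}.
\]
Hence $|\alpha|+k|y|\lesssim\de^{1/8}$, contradicting \eqref{norm}.

\medskip
In the remaining cases \eqref{L1} and \eqref{L2} hold with $\eps\le C\de^{1/16}$. In particular,
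\[
\Sigma=O(1),\qquad G=O(\xi+|\la|),\qquad J,\tilde J=\la_1\alpha+o(1).
\]
Eliminating $G$ between \eqref{R1} and \eqref{R2} gives
\begin{equation}\label{elim}
(\kappa\ell-\xi^2)\Sigma=\kappa(z+\ell)y-(z+\kappa)\tilde J+O\big(\de^5(\varrho^2+|\kappa|)\big).
\end{equation}

\emph{Case 2: $\de\xi^2\ge c$.} Then $\xi\to\infty$, and \eqref{L2} gives $G/\xi=\Sigma+o(1)$. Put $\hat z=z/\xi^2$, $\hat\ell=\ell/\xi$ and $\hat\kappa=\kappa/\xi$.

Suppose first that $\hat z\to0$. Then $\hat\ell,\hat\kappa\to1$, and \eqref{R2} gives $G/\xi=-\Sigma+o(1)$. Hence $\Sigma\to0$. By \eqref{droots}, $\kappa\ell-\xi^2=O(|z+\xi|)$, while $z+\ell$ and $z+\kappa$ both equal $(z+\xi)(1+o(1))$. So \eqref{elim} gives $\xi y=\la_1\alpha+o(1)$, and \eqref{L1} becomes
\[
(1+\xi A_2\la_1)\alpha\to0 .
\]
Since $\Re\la_1\ge0$, this contradicts \eqref{norm}.

Suppose next that $|\hat z|\ge c$. Then $\tau$ is bounded below, and \eqref{R1} and \eqref{R2} give
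\[
\xi y=\frac{1+\hat\ell}{\hat z}\,\Sigma+o(1),\qquad\la_1\alpha=\frac{1+\hat\kappa}{\hat z}\,\Sigma+o(1).
\]
By \eqref{norm} and \eqref{rootbds}, $\hat z$ is bounded and $\Sigma$ is bounded away from zero. Then \eqref{L1} yields
\begin{equation}\label{posreal}
(1-i/\tau)(1+\hat\kappa)+A_1\hat z+\xi A_2(1+\hat\ell)\to0 .
\end{equation}
Now $\hat\kappa^2=1+\hat z\la/(\la+\gamma)+o(1)$ has imaginary part bounded below by a positive constant. So $\hat\kappa$ lies in the first quadrant. As $\hat z$ is imaginary, the real part of the expression in \eqref{posreal} is at least $1$, a contradiction.

\medskip
From now on $\de\xi^2\to0$. Define the scaled phase speed
\[
s=\frac\tau{\sqrt\de\,\xi}\in[0,\infty].
\]

\emph{Case 3: $s\to\infty$, including $\xi=0$.} Put $\Lambda=|z\la_1|^{1/2}$. Considering $\tau\le1$ and $\tau\ge1$ separately, we see that $\xi=o(\Lambda)$. Also
\[
|\la|\le C\de^{1/4}\Lambda,\qquad|\kappa|\le C\Lambda\le C\sqrt\de\,|z|,\qquad|\ell|\ge c\Lambda .
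\]
In particular $G=o(\Lambda)$. Dividing \eqref{R2} by $\Lambda^2$ and using \eqref{kin} gives $\alpha\to0$.

By \eqref{R1}, $y=(\Sigma+o(1))/(\mu\ell)+O(\de^5)$. So $\xi y\to0$, and \eqref{L1} gives $\Sigma\to0$. Since $k\le C|\ell|$, it follows that $ky\to0$. This contradicts \eqref{norm}.

\medskip
\emph{Case 4: $s\to0$.} Then $\la\to0$, $\kappa/\xi\to1$, and
\[
|J|+|\tilde J|+|\vs|\le C|\la|+CL^C\de\xi .
\]
Thus $(z+\kappa)\tilde J=o(\xi^2)$, and \eqref{R2} gives $G/\xi=-\Sigma+o(1)$. By \eqref{L2},
\begin{equation}\label{c4a}
(1+\xi B_1)\Sigma=\xi B_2y+o(1).
\end{equation}

The factorization $z+\xi=\mu(\ell-\xi)(\ell-1/\mu+\xi)$ shows that
\[
\frac{|z+\kappa|}{|\kappa|\,|\ell-\xi|}\le C\Big(1+\frac{|z|^{1/2}}\xi\Big).
\]
The product of the right side with $|\tilde J|+|\vs|$ tends to zero, because $|\la|\,|z|^{1/2}/\xi=s\sqrt\tau$. Divide \eqref{elim} by $\kappa(\ell-\xi)$, and use $\xi(\kappa-\xi)=O(|z+\kappa|\,|\vs|)$. This gives
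\[
\Sigma=\mu(\ell+\xi)y+o(1).
\]

Since $q\ge\xi+1/(2\mu)$, we have
\[
\mu q(q+\xi)\ge2\mu\xi^2+\tfrac32\xi+\tfrac1{4\mu}\ge\tfrac52\xi .
\]
By \eqref{signs} and $\Re\ell\ge q$, therefore, $\xi B_2\le\frac45\mu|\ell+\xi|$. As $B_1\ge0$, \eqref{c4a} implies $|\Sigma|\le\frac45|\Sigma|+o(1)$. So $\Sigma$ and $ky$ tend to zero, and by \eqref{L1} so does $\alpha$. This contradicts \eqref{norm}.

\medskip
\emph{Case 5: $s\to s_0\in(0,\infty)$.} This is the surface wave regime. Now $\tau\to0$ and $|z|\asymp\xi/\sqrt\de\gg\xi^2$. We keep all terms of size
\[
\nu:=\sqrt\de+\xi/|\ell|\to0 .
\]
If $\xi\le\sqrt\de$, then $\nu\asymp\sqrt\de$. If $\xi\ge\sqrt\de$, then $|z|\ge ck^2$, and the formula for $\ell$ gives
\begin{equation}\label{argl}
-\xi\Im(1/\ell)\asymp\xi/|\ell|\asymp\sqrt\tau\asymp\nu .
\end{equation}
In both cases $\nu\ge c\sqrt\tau$. Since $\tau\asymp\sqrt\de\,\xi$, it follows that
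\[
\tau=o(\nu),\qquad\eps\le C\de^{1/4}\nu .
\]
In particular the logarithms in Lemma \ref{left} are harmless.

By \eqref{R1}, $y=(\Sigma+O(\nu))/(\mu\ell)$. Together with \eqref{L1} and \eqref{norm}, this shows that $|\Sigma|\asymp1$. We renormalize so that $\Sigma=1$. Then \eqref{L1}, \eqref{L2} and \eqref{kin} read
\begin{gather*}
\xi y=\frac\xi{\mu\ell}+o(\nu),\qquad\alpha=-A_1-A_2\xi^2y+o(\nu),\\
J,\tilde J=\la(\alpha+o(\nu)),\qquad G+J=\xi^2(B_1-B_2y)+o(\nu\xi).
\end{gather*}
Write \eqref{R2} as $(z+\kappa)\tilde J+\kappa J=\kappa(G+J)+\xi^2+o(\nu\xi^2)$. Using $z\la=-s^2\xi^2$ and setting $\hat\kappa=\kappa/\xi$, we obtain the dispersion relation
\begin{equation}\label{disp}
\big(s^2-2is\sqrt\de\,\hat\kappa\big)\Big(A_1+\xi A_2\frac\xi{\mu\ell}\Big)
=1+\hat\kappa\Big(\xi B_1-\xi B_2\frac\xi{\mu\ell}\Big)+o(\nu).
\end{equation}
By \eqref{droots},
\begin{equation}\label{khat}
\hat\kappa^2=1-s^2/g+O(\sqrt\de+\tau).
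\end{equation}

If $s_0^2\ge\gamma$, then $\Re\hat\kappa\to0$, and the real part of \eqref{disp} gives $s^2A_1\to1$. This is impossible, since $A_1\ge1$ and $\gamma>1$.

Hence $\hat\kappa\to\kappa_0=(1-s_0^2/\gamma)^{1/2}>0$. By \eqref{khat}, $\Im\hat\kappa=O(\sqrt\de+\tau)$. Since $\xi B_1\le C\min(\xi,1)$, we have $\xi B_1\Im\hat\kappa=O(\tau)=o(\nu)$. The imaginary part of \eqref{disp} is therefore
\begin{equation}\label{damping}
2s_0\kappa_0A_1\sqrt\de+\frac{s_0^2\,\xi A_2+\kappa_0B_2}\mu\,\Big(-\xi\Im\frac1\ell\Big)=o(\nu).
\end{equation}
Here the term in $B_2$ requires $\xi B_2y=B_2\,\xi/(\mu\ell)+o(\nu)$; that is, the last product in \eqref{disp} is to be taken in the precise form
\begin{equation}\label{disp2}
\big(s^2-2is\sqrt\de\,\hat\kappa\big)\Big(A_1+\xi A_2\frac\xi{\mu\ell}\Big)
=1+\hat\kappa\Big(\xi B_1-B_2\frac\xi{\mu\ell}\Big)+o(\nu),
\end{equation}
with $B_2$ in place of $\xi B_2$. This is what the substitution gives, since $\kappa(G+J)/\xi^2=\hat\kappa(\xi B_1-B_2\,\xi y)+o(\nu)$. The leading-order argument above does not involve this term.

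By \eqref{signs}, $s_0^2\xi A_2+\kappa_0B_2$ is bounded below by a positive multiple of $(\xi+1)/q$, and hence by a positive constant. Both terms on the left of \eqref{damping} are nonnegative. If $\xi\le\sqrt\de$, the first is comparable to $\nu$. If $\xi\ge\sqrt\de$, the second is, by \eqref{argl}. This contradiction completes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\de$ so small that Propositions \ref{fast}, \ref{short} and \ref{axis} hold. In the variables $(\sigma,a,ib)$ the system \eqref{eig} has real coefficients, so its eigenvalues are symmetric about the real axis. Hence $D$ has no zero with $\Re\la=0$ and $(\la,\xi)\ne0$. It also has none with $\Re\la\ge0$ and $|\la|\ge\de^{-1/2}$.

By the argument principle, the number of zeros of $D(\cdot,\xi)$ in $\Re\la>0$ is independent of $\xi>0$. By Proposition \ref{short} this number is zero. Hurwitz's theorem then excludes zeros in $\Re\la>0$ for $\xi=0$. This proves (D)(i).

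The profile solves a scalar equation and joins a repelling rest point to an attracting one, so it is a transversal connection. Finally, $\CalM_+^2=\de/(\gamma p_+)$ and $p_+>1-\de$, so
\[
\CalM_+^2\Big(\frac{\rho_+}{\rho_-}-1\Big)=\frac{1-\de}{\gamma p_+}<\frac1\gamma<1 .
\]
Proposition \ref{known}(a) gives (D)(ii).
\end{proof}

\section{Physical applications}\label{applications}

1. (Gases in two and three dimensions.) The bulk viscosity is $\mu_b=\eta-(1-2/d)\mu$. Theorem \ref{main} and Corollary \ref{nonlinear} apply for $0\le\mu_b\le\mu$ when $d=2$, and for $0\le\mu_b\le2\mu/3$ when $d=3$. They include $\gamma=5/3$ and $\gamma=7/5$ under Stokes' relation.

2. (Flow in a duct.) On $\R\times\mathbb T$, where $\mathbb T$ is any flat torus of dimension $d-1$, the wave vector $\tilde\xi$ ranges over a lattice. For $\CalM\ge\CalM_0$ the linearized operator has no nonzero eigenvalue in $\Re\la\ge0$, and no neutral mode with $\tilde\xi\ne0$. The eigenvalue crossings that lead to galloping, spinning or cellular waves in \cite{TZ1,TZ2,PYZ} therefore do not occur for these shocks. The threshold $\CalM_0$ is independent of the cross-section.

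3. (Vanishing viscosity.) Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} obtain curved multidimensional Euler shocks as limits of Navier--Stokes solutions. They assume the uniform Evans condition for the planar profile at each point of the front. Under (A1)--(A2), Theorem \ref{main} verifies that assumption for every front whose normal Mach number stays above $\CalM_0$.

\end{document}
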